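\documentclass[11pt]{article}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rh}{\widehat{\mathbb R}}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ca}{\mathsf C}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\1}{\mathbf 1}
\newcommand{\hf}{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ch}{ch}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
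\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\title{The essential singularity at the mobility edge\\
for the Anderson model on the Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Anderson model on the regular tree of any degree $K+1\geq3$,
for a class of single-site densities containing the uniform, Gaussian and
Cauchy laws. We determine, up to bounded factors, the typical local density of
states and the second moment of the Green function at $E+\ii\eta$, uniformly as
$\eta\downarrow0$ and across mobility edges. They are comparable to
$\eta+\ee^{-\pi/\omega}$ and to its reciprocal, where $\frac12\pm\ii\omega$
are the roots of the eigenvalue equation of Abou-Chacra, Anderson and Thouless,
and $\omega=0$ in the localized phase. This proves the essential singularity
predicted by Mirlin and Fyodorov, with the predicted constant in the exponent.
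We also show that the mobility edge belongs to the localized phase and that the
averaged inverse participation ratio jumps there. The critical exponent is
$1/2$ at every transversal edge. For Cauchy disorder at the band centre, we
prove that the critical strength is unique and that the crossing is transversal
for every $K$. The proofs treat the recursion for the Green function as a
Fisher--KPP equation on the hyperbolic plane.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}
Fix an integer $K\geq2$, and let $\mathbb T$ be the infinite tree in which each
vertex has $K+1$ neighbours. This paper concerns the critical behaviour of the
Anderson model on $\mathbb T$. We prove matching upper and lower bounds for the
local density of states that hold in both phases and at the transition. These
bounds give the rate at which the order parameter vanishes at a mobility edge,
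and they describe the localized states up to the edge.

The model was introduced by Anderson \cite{Anderson}. On the tree, Abou-Chacra,
Anderson and Thouless \cite{AAT} linearized the recursion for the Green function
in its imaginary part. They located the transition by the equation
$K\lambda(\frac12)=1$, where $\lambda(s)$ is the principal eigenvalue of an
integral operator. The critical behaviour was derived by supersymmetric methods,
by Zirnbauer \cite{Zirnbauer} and Efetov \cite{Efetov} for the nonlinear sigma
model and by Mirlin and Fyodorov \cite{MF91,MF94} for the Anderson model.
According to these works, the typical local density of states vanishes like
$\exp(-A|E-E_c|^{-1/2})$ on the delocalized side, the second moment diverges at
the reciprocal rate, and the inverse participation ratio is discontinuous.
Tikhonov and Mirlin \cite{TM} expressed $A$ through the complex roots of
$K\lambda(s)=1$ and tested the formula numerically; see also Biroli, Hartmann
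and Tarzia \cite{BHT}. The exponent has been disputed: Kravtsov, Altshuler and
Ioffe \cite{KAI} argued for $1$ in place of $1/2$. Monthus and Garel \cite{MG}
developed the analogy between this transition and travelling waves.

Rigorous work has concentrated on the phase diagram. Aizenman and Molchanov
\cite{AM} proved localization at large disorder and extreme energies. Klein
\cite{Klein} proved delocalization at weak disorder, and Froese, Hasler and
Spitzer \cite{FHS} gave a proof using hyperbolic geometry. Aizenman and Warzel
\cite{AW} found a criterion for absolutely continuous spectrum that complements
the localization criterion, apart from the case of equality. Bapst \cite{Bapst}
computed the critical disorder as $K\to\infty$. Aggarwal and Lopatto \cite{AL}
established mobility edges for large $K$ and unbounded potentials through a
Perron--Frobenius analysis of the operator of \cite{AAT}. These results do not
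give the size of the order parameter near an edge, and we know of no earlier
proof of the predicted critical behaviour for any $K$ or any potential. The
closest result concerns the $\mathbb H^{2|2}$ spin model on a tree, for which
Poudevigne and Wildemann \cite{PW} proved an essential singularity with
different constants in the upper and lower exponents.

Our method comes from the work of Hu and Wang \cite{HW} on periodic lattice
Fisher--KPP equations. They weight the solution with the principal eigenfunction
of the critically tilted linearization, so that only the nonnegative quadratic
loss remains in the balance of weighted mass. We carry this idea over to the law
of the Green function.

Let $H$ act on $\ell^2(\mathbb T)$ by
$(H\phi)(x)=\sum_{x'\sim x}\phi(x')+V_x\phi(x)$. The $V_x$ are independent, with
a common density $\rho$ of bounded variation satisfying
\begin{equation}\label{eq:rho}
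 \rho(v)+|\dd\rho|([v,v+1])\leq\frac{C}{1+v^2}\quad\text{for }v\in\R.
\end{equation}
Fix a vertex $o$. For $z=E+\ii\eta$ in the upper half-plane $\HH$, put
$G(o,x;z)=\langle\delta_o,(H-z)^{-1}\delta_x\rangle$ and $G(z)=G(o,o;z)$. Let
$\Gamma(z)$ be the corresponding diagonal entry at the root of the rooted
$K$-ary tree. The Schur complement formula gives
\begin{equation}\label{eq:recursion}
 \Gamma=\Bigl(V-z-\sum_{j=1}^K\Gamma_j\Bigr)^{-1},\qquad
 G=\Bigl(V-z-\sum_{j=1}^{K+1}\Gamma_j\Bigr)^{-1},
\end{equation}
where $V$ has density $\rho$, the $\Gamma_j$ are copies of $\Gamma$, and all are
independent. Fix a compact interval $I$ and a set $\Omega$ with
\begin{equation}\label{eq:I}
 I\subset\supp\rho+(-2\sqrt K,2\sqrt K),\qquad
 \Omega=\{E+\ii\eta:E\in I,\ 0<\eta\leq1\}.
\end{equation}
The almost sure spectrum is $\supp\rho+[-2\sqrt K,2\sqrt K]$, so \eqref{eq:I}
keeps $I$ away from the spectral edges.

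We write $f\asymp g$ when $cg\leq f\leq Cg$. The positive constants $c,C$ may
depend on $K$, $\rho$, $I$ and any fixed real exponent, but not on $z$. They are
also uniform over the densities $\gamma^{-1}\rho(\cdot/\gamma)$, for $\gamma$ in
a compact subset of $(0,\infty)$ on which \eqref{eq:I} holds: it suffices to
include $\gamma$ among the parameters in the compactness arguments below.

Throughout, $\Ca$ is a standard Cauchy variable independent of everything else.
Let $\mu_z$ be the density of $\Re\Gamma(z)+\Ca\Im\Gamma(z)$, and let
$\xi_1,\xi_2,\ldots$ be independent with this density. As in Miller and Derrida
\cite{MD}, this smearing produces a solution of the real recursion
\begin{equation}\label{eq:real}
 \xi_1\overset{\mathrm{law}}=\frac1{W-\xi_1},\qquad
 W=V-E-\eta\Ca-\xi_2-\cdots-\xi_K.
\end{equation}
With $\Rh=\R\cup\{\infty\}$, the operator of \cite{AAT} takes the form
\begin{equation}\label{eq:transfer}
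 \mathcal T_sf(x)=\EE\Bigl[|W-x|^{-2s}f\Bigl(\frac1{W-x}\Bigr)\Bigr],
 \qquad (1+x^2)^sf\in C(\Rh).
\end{equation}
For $0<s<1$, let $\lambda_z(s)$ be its principal eigenvalue. By
Lemma~\ref{lem:spectral}, there is $\omega_0>0$ such that $\lambda_z$ extends
analytically to $\mathcal S=\{|s-\frac12|\leq2\omega_0\}$, and
$\lambda_z(\frac12+\ii\omega)$ is real and strictly decreasing for
$0\leq\omega\leq\omega_0$. Define
\begin{equation}\label{eq:omega}
 \omega(z)=\max\bigl(\{0\}\cup\{\omega\in[0,\omega_0]:
       K\lambda_z(\hf+\ii\omega)\geq1\}\bigr),\qquad
 \Theta(z)=\eta+\ee^{-\pi/\omega(z)},
\end{equation}
with $\ee^{-\pi/0}=0$. Thus $\omega(z)=0$ exactly when
$K\lambda_z(\frac12)\leq1$. When $K\lambda_z(\frac12)$ is slightly larger than
one, $\frac12\pm\ii\omega(z)$ solve $K\lambda_z(s)=1$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:rho} and \eqref{eq:I}. Uniformly for $z\in\Omega$:
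\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $a\in(-\frac12,\frac12)$, one has
$\EE(\Im G(z))^a\asymp\Theta(z)^a$. In particular,
\begin{equation}\label{eq:typical}
 \EE\,\bigl|\log\Im G(z)-\log\Theta(z)\bigr|\leq C.
\end{equation}
\item $\EE|G(z)|^2\asymp\Theta(z)^{-1}$.
\end{enumerate}
\end{theorem}

To pass to real energies, put
\[
 \LL=\Bigl\{E\in I:\liminf_{\eta\downarrow0}K\lambda_{E+\ii\eta}(\hf)\leq1\Bigr\}.
\]
A mobility edge is a point of $\LL$ in the closure of $I\setminus\LL$.

\begin{theorem}\label{thm:edge}
Assume \eqref{eq:rho} and \eqref{eq:I}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $\LL$ is closed, and
$\liminf_{\eta\downarrow0}\Theta(E+\ii\eta)>0$ for $E\in I\setminus\LL$. On a
neighbourhood $U$ of $\LL$ in $I$, the limit
$\lambda_E(s)=\lim_{\eta\downarrow0}\lambda_{E+\ii\eta}(s)$ exists for
$s\in\mathcal S$ and is $C^1$ in $E$. With $\omega(E)$ defined by
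\eqref{eq:omega},
\begin{equation}\label{eq:real-theta}
 \Theta(E+\ii\eta)\asymp\eta+\ee^{-\pi/\omega(E)}
 \quad\text{for }E\in U,\ 0<\eta\leq1.
\end{equation}
\item For each $a\in(0,\frac12)$,
\[
 \sup_{E\in\LL}\EE\Bigl(\lim_{\eta\downarrow0}
       \sum_{x\in\mathbb T}|G(o,x;E+\ii\eta)|^2\Bigr)^a<\infty.
\]
\item If $E_c$ is a mobility edge and $E\to E_c$ in $I\setminus\LL$, then
\begin{equation}\label{eq:exponent}
 |E-E_c|^{1/2}\frac{\pi}{\omega(E)}\to
 A=\pi\left(\frac{\partial_s^2\lambda_{E_c}(\hf)}
                 {2|\partial_E\lambda_{E_c}(\hf)|}\right)^{1/2}\in(0,\infty].
\end{equation}
\end{enumerate}
\end{theorem}

By \eqref{eq:typical}--\eqref{eq:exponent}, the typical value of $\Im G$ in the
limit $\eta\downarrow0$ is at most $C\exp(-c|E-E_c|^{-1/2})$ near every mobility
edge. Hence the transition is always of infinite order. At a transversal edge,
where $\partial_E\lambda_{E_c}(\frac12)\neq0$, the typical value is
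$\exp(-(A+o(1))|E-E_c|^{-1/2})$.

The supremum in part~(ii) includes the edges themselves. The next statement is
the corresponding fact about eigenfunctions. Let $\nu_o$ be the spectral measure
of $H$ at $\delta_o$. For a simple eigenvalue $E$ with normalized eigenfunction
$\phi$, one has $\nu_o(\{E\})^2=|\phi(o)|^4$.

\begin{corollary}\label{cor:ipr}
Under \eqref{eq:rho} and \eqref{eq:I}, uniformly over Borel sets $B\subset I$,
\[
 \EE\sum_{E\in B}\nu_o(\{E\})^2\asymp|B\cap\LL|,
\]
where $|\cdot|$ is Lebesgue measure.
\end{corollary}

Thus the averaged inverse participation ratio stays bounded below up to the edge
and vanishes beyond it. For Cauchy disorder we can also verify transversality,
in the usual setting where $E=0$ and the strength of the disorder varies.

\begin{theorem}\label{thm:cauchy}
Let $\rho(v)=\gamma/(\pi(v^2+\gamma^2))$. For every $K\geq2$ there are
$\gamma_c\in[K-1,\infty)$ and $A_K\in(0,\infty)$ such that
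\[
 \exp\bigl(\EE\log\Im G(\ii\eta)\bigr)\asymp\frac1{\EE|G(\ii\eta)|^2}\asymp
 \begin{cases}
 \eta+\exp\bigl(-A_K(\gamma_c-\gamma)^{-1/2}\bigr),&\gamma<\gamma_c,\\
 \eta,&\gamma\geq\gamma_c,
 \end{cases}
\]
uniformly for $0<\eta\leq1$ and $\gamma$ in compact subsets of $(0,\infty)$. The
constant $A_K$ is given by \eqref{eq:AK}.
\end{theorem}

\paragraph{Comparison with the Fisher--KPP equation.}
The law of $\Gamma$ plays the part of a front in the hyperbolic plane, located
at distance $R\approx\log(1/\Im\Gamma)$ from $\ii$. The nonlinearity acts only
when two branches in \eqref{eq:recursion} have comparable imaginary parts, so it
is quadratic. Lemma~\ref{lem:identity} is the analogue of the weighted mass
balance and the amplitude formula in \cite[Lemma~3.1 and Theorem~1.3]{HW}. The
double root in \cite{HW} splits here into $\frac12\pm\ii\omega$, and the linear
prefactor becomes a sine, as for fronts with a cutoff \cite{BD}. The weighted
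loss is then essentially a multiple of $\sin\omega R$, and its vanishing locates
the front at $\pi/\omega$. We also use the fact, from
\cite[Lemmas~2.8 and~3.1]{HW}, that a bound by one and the spreading of the
tilted walk gain a factor $t^{-1/2}$ at the critical tilt. In
Lemma~\ref{lem:contraction} this gain gives regularity across the edge. The
recursion \eqref{eq:recursion} has no comparison principle. We recover the sign
of the loss from the harmonic representation in Lemma~\ref{lem:harmonic}.

Section~\ref{sec:spectral} constructs the weights. The two bounds behind
Theorem~\ref{thm:main} occupy Sections~\ref{sec:upper} and~\ref{sec:lower}.
Section~\ref{sec:edge} treats real energies, and Section~\ref{sec:cauchy} treats
Cauchy disorder.

\section{The principal eigenvalue and weights on the half-plane}\label{sec:spectral}
We use the Krein--Rutman theorem \cite[Theorem~19.3]{Deimling} in the following
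form. If a compact operator on $C(\Rh)$ maps nonzero nonnegative functions to
strictly positive ones, then its spectral radius is an algebraically simple
eigenvalue with a positive eigenfunction, and the remaining spectrum has smaller
modulus. We also use the analytic dependence of an isolated simple eigenvalue
and its projection on the operator \cite[Chapter~VII]{Kato}.

For $w\in\R$, set
\[
 g_w(x)=\frac1{w-x},\qquad\sigma(w,x)=\frac{1+x^2}{1+(w-x)^2},\qquad
 \ch(x,x')=\frac{|x-x'|}{\sqrt{(1+x^2)(1+x'^2)}},
\]
extended continuously to $\Rh$. The map $g_w$ is a hyperbolic isometry of $\HH$.
The chordal distance $\ch$ is at most one, and
\begin{equation}\label{eq:chordal}
 \ch(g_wx,g_wx')=\ch(x,x')\sqrt{\sigma(w,x)\sigma(w,x')}.
\end{equation}
Let $\XX$ be the space with norm
$\|\nu\|_\XX=\operatorname{ess\,sup}(1+t^2)|\nu(t)|$. Write
$\check\nu(t)=\nu(-t)$ and $\iota\nu(t)=t^{-2}\nu(1/t)$. The map $\iota$ is an
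isometry of both $\XX$ and $L^1$. The identity
\begin{equation}\label{eq:cauchy-conv}
 \int_\R\frac{\dd w}{(1+w^2)(1+(w-x)^2)}=\frac{2\pi}{4+x^2}
\end{equation}
shows that convolution is bounded on $\XX$. Moreover, if $\|\nu_i\|_1\leq1$ and
$|\nu_i(t)|\leq bt^{-2}$ for $i\leq n$, then
\begin{equation}\label{eq:splitting}
 |\nu_1*\cdots*\nu_n(t)|\leq n^3bt^{-2},
\end{equation}
because one of $n$ numbers with sum $t$ has modulus at least $|t|/n$. Let $q_z$
be the density of $W$.

\begin{lemma}\label{lem:compact}
For $z\in\Omega$, equation \eqref{eq:real} holds, that is,
$\mu_z=\iota(q_z*\check\mu_z)$. Furthermore,
\[
 \|\mu_z\|_\XX+\|q_z\|_\XX+\|q_z'\|_\XX\leq C,\qquad
 \EE q_z(\xi_1+\xi_2)\geq c.
\]
The closure $\mathcal Q$ of $\{q_z:z\in\Omega\}$ in $L^1$ is compact, and each
$q\in\mathcal Q$ has support $\R$.
\end{lemma}
\begin{proof}
The law of $\Re\zeta+\Ca\Im\zeta$ is the harmonic measure of $\HH$ from $\zeta$.
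Under convolution these laws add their parameters, and $g_w$ sends the law with
parameter $\zeta$ to the law with parameter $g_w\zeta$. Conditioning on $V$ and
the $\Gamma_j$ in \eqref{eq:recursion} therefore gives \eqref{eq:real}.

Both $q_z$ and $q_z*\check\mu_z$ are bounded by $\|\rho\|_\infty$. Hence
$\mu_z(t)\leq\|\rho\|_\infty t^{-2}$. By \eqref{eq:splitting}, both functions
are also at most $Ct^{-2}$. This bounds $q_z$ and $\mu_z$ in $\XX$. The density
$n_z$ of $W-V$ is then bounded, since $K\geq2$, and so it is bounded in $\XX$ by
\eqref{eq:splitting}. The bound on $q_z'=\dd\rho*n_z$ follows from
\eqref{eq:rho} and \eqref{eq:cauchy-conv}.

Every sequence in $\Omega$ has a subsequence along which $z$ converges and
$\mu_z$ converges weakly to a probability density $\mu$. Because of the
convolution with $\rho$, the densities $q_z$ converge in $L^1$, and then
uniformly, to some $q$. Equation \eqref{eq:real} passes to the limit. It shows
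that the support of $\mu$ in $\Rh$ is invariant under $x\mapsto1/(v-E-Kx)$ for
each $v\in\supp\rho$. If $|v-E|<2\sqrt K$, this map is elliptic, and for all but
countably many such $v$ it is conjugate to an irrational rotation. By
\eqref{eq:I}, $\rho$ gives positive mass to this interval of $v$. Thus $\mu$,
and hence $q$, has full support. Finally, $\int q\,(\mu*\mu)>0$ because $q$ is
continuous and nonzero. As the sequence was arbitrary, this gives the uniform
lower bound.
\end{proof}

For $\nu\in\XX$, $F\in C(\Rh)$ and $0\leq\Re s<1$, define
\begin{equation}\label{eq:T}
\begin{split}
 T_s[\nu]F(x)&=\int_\R\nu(w)\sigma(w,x)^sF(g_wx)\,\dd w\\
 &=(1+x^2)^s\int_\R\nu(x+u)(1+u^2)^{-s}F(1/u)\,\dd u,
\end{split}
\end{equation}
the second formula being for $x\in\R$. By H\"older's inequality and
\eqref{eq:cauchy-conv},
\begin{equation}\label{eq:T-bound}
 \|T_s[\nu]\|\leq\|\nu\|_1^{1-\Re s}\,(2\pi\|\nu\|_\XX)^{\Re s}.
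\end{equation}
For $q\in\mathcal Q$ write $T_s=T_s[q]$, and let $W$ have density $q$.
Multiplication by $(1+x^2)^{-s}$ conjugates $T_s$ to \eqref{eq:transfer}.

\begin{lemma}\label{lem:spectral}
The following statements hold uniformly in $q\in\mathcal Q$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For fixed $s\in(0,1)$, the spectral radius $\lambda(s)\asymp1$ of $T_s$ is
a simple, strictly dominant eigenvalue with an eigenfunction $F_s\asymp1$. One
has $\lambda(s)=\lambda(1-s)$, and $\lambda(a)-\lambda(a')\geq c$ for fixed
$0<a<a'\leq\frac12$.
\item For some $\omega_0\in(0,\frac1{16}]$, both $\lambda(s)$ and $F_s$ extend
analytically to $\mathcal S$. There the $F_s$ are uniformly bounded and
uniformly H\"older continuous for $\ch$, and
$\|T_s^n\|\leq C|\lambda(s)|^n$. The eigenvalues for $q,\tilde q\in\mathcal Q$
differ by at most $C\|q-\tilde q\|_1^{1/4}$.
\item $\lambda''(\frac12)\asymp1$. For $|\omega|\leq\omega_0$, the function
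$\lambda(\frac12+\ii\omega)$ is positive and even, and its derivative with
respect to $\omega^2$ lies in $[-C,-c]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $\nu$ has compact support. Then $T_s[\nu]$ preserves $C(\Rh)$
and is analytic in $s$. By the second formula in \eqref{eq:T}, the image of the
unit ball is equicontinuous at each finite point. As $x\to\infty$, one has
$g_wx\to0$ and $\sigma(w,x)\to1$ uniformly on $\supp\nu$. A second application
therefore gives equicontinuity on $\Rh$, so $T_s[\nu]^2$ is compact. By
truncation and \eqref{eq:T-bound}, $T_s$ preserves $C(\Rh)$ and has a compact
square. For $0<\Re s<1$ it is analytic in $s$ and jointly norm continuous in
$(q,s)$.

For real $s$, full support of $q$ makes $T_s^2$ strictly positive. Apply the
Krein--Rutman theorem to $T_s^2$, and let $F_s$ be the principal spectral
projection of the constant $1$. Perturbation theory, \eqref{eq:T-bound} and
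compactness of $\mathcal Q$ give the first assertion of (i) and all of (ii)
except H\"older continuity.

Put $f_s=(1+x^2)^{-s}F_s$. For $s\in\mathcal S$, the second formula in
\eqref{eq:T} shows that $f_s$ is Lipschitz on $\R$. Hence
$|F_s'(x)|\leq C(1+x^2)$. For large $|x|$, split the expectation in
\[
 \lambda(s)\bigl(F_s(x)-F_s(\infty)\bigr)
   =\EE\bigl[\sigma(W,x)^sF_s(g_Wx)-F_s(0)\bigr]
\]
at $|W|=|x|^{1/2}$. Below this threshold the integrand is $O(|x|^{-1/2})$. The
other event has probability $O(|x|^{-1/2})$, and $\EE\sigma(W,x)\leq C$. By
H\"older's inequality, $|F_s(x)-F_s(\infty)|\leq C|x|^{-1/8}$. These two power
bounds give H\"older continuity in the variable $1/x$ near zero, and thus on
$\Rh$.

For real $s$, put $\tilde f_s(u)=|u|^{-2s}f_s(1/u)$. The eigenvalue equations
give
\begin{equation}\label{eq:duality}
 \lambda(s)\int f_s\tilde f_{1-s}
 =\iint q(x+u)\tilde f_s(u)\tilde f_{1-s}(x)\,\dd u\,\dd x
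 =\lambda(1-s)\int\tilde f_sf_{1-s}.
\end{equation}
The two outer integrals are finite and positive, and they agree by the
substitution $x=1/u$. Hence $\lambda(s)=\lambda(1-s)$ and
$\lambda'(\frac12)=0$.

For the second derivative we use a corrector, as in \cite[Lemma~2.5]{HW}. Let
$\widehat\EE_x$ be the expectation tilted by
$\sigma(W,x)^{1/2}F_{1/2}(g_Wx)/(\lambda(\frac12)F_{1/2}(x))$. The tilted chain
$x\mapsto g_Wx$ is Feller on $\Rh$ and has an invariant probability $\varpi$,
which has full support. Put $\chi=\partial_s\log F_s|_{s=1/2}$. Differentiate
$\EE[\sigma(W,x)^sF_s(g_Wx)/F_s(x)]=\lambda(s)$ twice and integrate against
$\varpi$. This gives
\[
 \frac{\lambda''(\hf)}{\lambda(\hf)}
 =\int\widehat\EE_x\bigl(\log\sigma(W,x)+\chi(g_Wx)-\chi(x)\bigr)^2\,\varpi(\dd x).
\]
If this vanished, the bracket would vanish for all $(W,x)$ by continuity. But
$g_{5/2}(2)=2$ and $\sigma(\frac52,2)=4$. Hence $\lambda''(\frac12)>0$, and
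compactness makes the bound uniform. The symmetry now gives (iii) after
decreasing $\omega_0$. Finally, $\lambda(s)=\lim_n(T_s^n1(0))^{1/n}$ is
log-convex by H\"older's inequality. It is therefore strictly decreasing on
$(0,\frac12]$, and compactness completes (i).
\end{proof}

Call $s$ admissible if $s\in(0,\frac12)$, or if $s=\frac12+\ii\omega$ with
$|\omega|\leq\omega_0$. For $\zeta=x+\ii y\in\HH$, let $d=d(\zeta)$ be the
hyperbolic distance to $\ii$. Then
\begin{equation}\label{eq:distance}
 2\cosh d(\zeta)=\frac{1+|\zeta|^2}y,\qquad
 2\cosh d(g_w\zeta)=\frac{1+|w-\zeta|^2}y,\qquad y\geq\ee^{-d(\zeta)}.
\end{equation}
Our weights are the Poisson transforms of the eigenfunctions:
\begin{equation}\label{eq:weight}
 \varphi_s(\zeta)=\int_\R\mathsf p(\zeta,t)^sf_{1-s}(t)\,\dd t,\qquad
 \mathsf p(\zeta,t)=\frac y{|\zeta-t|^2}.
\end{equation}
Write $P\phi(\zeta)=\EE\phi(g_W\zeta)$ and
$S_\omega(r)=\sin(\omega r)/\omega$, with $S_0(r)=r$. For $s=\frac12+\ii\omega$,
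\begin{equation}\label{eq:sine}
 \ee^{-sr}\int_{\ee^{-r}}^1t^{-2s}\,\dd t=\ee^{-r/2}S_\omega(r).
\end{equation}

\begin{lemma}\label{lem:weights}
For admissible $s$, the function $\varphi_s$ is bounded and
$P\varphi_s=\lambda(s)\varphi_s$. For fixed $a\in(0,\frac12)$, one has
$\varphi_a\asymp\ee^{-ad}$. There is a function $\beta\asymp1$ on $\HH$ such
that, uniformly in $\zeta$ and $|\omega|\leq\omega_0$,
\begin{equation}\label{eq:weight-expansion}
 \varphi_{1/2+\ii\omega}(\zeta)=\ee^{-d/2}\bigl[\beta(\zeta)S_\omega(d)+O(1)\bigr].
\end{equation}
\end{lemma}
\begin{proof}
For a real M\"obius map $g$ preserving $\HH$, one has
$\mathsf p(g\zeta,gt)g'(t)=\mathsf p(\zeta,t)$. Consequently,
\begin{equation}\label{eq:covariance}
 \varphi_s(g\zeta)=\int_\R\mathsf p(\zeta,t)^sg'(t)^{1-s}f_{1-s}(gt)\,\dd t.
\end{equation}
Averaging over $g=g_W$ gives
$P\varphi_s=\lambda(1-s)\varphi_s=\lambda(s)\varphi_s$. Next write
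$\zeta=k(\ii\ee^{-d})$, where $k$ is a rotation about $\ii$ and hence a chordal
isometry. Then \eqref{eq:covariance} reads
\begin{equation}\label{eq:polar}
 \varphi_s(\zeta)=\ee^{-sd}\int_\R(t^2+\ee^{-2d})^{-s}(1+t^2)^{s-1}F_{1-s}(kt)\,\dd t.
\end{equation}
For $s=a<\frac12$, the integral lies between two positive constants. For
$\Re s=\frac12$, the regions $|t|\leq\ee^{-d}$ and $|t|\geq1$ contribute $O(1)$.
In between, the integrand is
$|t|^{-2s}F_{1-s}(k0)+O(\ee^{-2d}|t|^{-3}+|t|^{\alpha-1})$, where $\alpha>0$ is
the H\"older exponent in Lemma~\ref{lem:spectral}. The error has a bounded
integral. Since $F_{1-s}=F_{1/2}+O(\omega)$ and $|\omega S_\omega|\leq1$,
formula \eqref{eq:sine} gives \eqref{eq:weight-expansion} with
$\beta=2F_{1/2}(k0)$.
\end{proof}

For $s$ admissible or in $\mathcal S$, define
\begin{equation}\label{eq:h}
 h_s(t)=2\sin(\pi s)\int_\R\rho(E+t+u)(1+u^2)^{s-1}F_{1-s}(1/u)\,\dd u.
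\end{equation}
This function is bounded and Lipschitz on $\R$, and it is analytic in
$s\in\mathcal S$. We denote its bounded harmonic extension to $\HH$ by the same
letter. Put
\[
 k_s(r,y)=\Bigl(\frac y{r(r+2y)}\Bigr)^s\quad\text{for }r>0,\ y\geq0.
\]

\begin{lemma}\label{lem:harmonic}
For admissible $s$ and $\zeta=x+\ii y\in\HH$,
\begin{equation}\label{eq:harmonic}
 \EE\varphi_s(g_{V-E}\zeta)=\int_0^\infty h_s(\zeta+\ii r)k_s(r,y)\,\dd r.
\end{equation}
Moreover,
\begin{equation}\label{eq:h-bounds}
 |h_s(x+\ii r)|\leq C(1+r)^{\Re s-1},\qquad
 |h_s(x+\ii r)-h_s(x)|\leq Cr^{1/8},
\end{equation}
and $h_{1/2}$ has a positive lower bound, independent of $z$, on each bounded
subset of $\HH\cup\R$.
\end{lemma}
\begin{proof}
With $v=r(r+2y)$, one has $|\zeta+\ii r-t|^2=|\zeta-t|^2+v$ and
$\dd v=2(y+r)\,\dd r$. Therefore
\[
 \int_0^\infty\mathsf p(\zeta+\ii r,t)k_s(r,y)\,\dd r
 =\frac{y^s}2\int_0^\infty\frac{v^{-s}\,\dd v}{|\zeta-t|^2+v}
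 =\frac{\pi}{2\sin\pi s}\,\mathsf p(\zeta,t)^s.
\]
By \eqref{eq:covariance}, the left side of \eqref{eq:harmonic} is
$(2\sin\pi s)^{-1}\int\mathsf p(\zeta,t)^sh_s(t)\,\dd t$. Since $\mathsf p/\pi$
is the Poisson kernel, Fubini's theorem gives \eqref{eq:harmonic}.

As $\Re s\leq\frac12$, \eqref{eq:cauchy-conv} and the Cauchy--Schwarz inequality
give $|h_s(t)|\leq C(1+|t|)^{-1}$. Thus $h_s$ is bounded in $L^p(\R)$ with
$1/p=1-\Re s$, and H\"older's inequality gives the first bound in
\eqref{eq:h-bounds}. The second difference is at most $C\EE\min(1,r|\Ca|)$. The
last assertion follows from \eqref{eq:h} and $F_{1/2}\asymp1$.
\end{proof}

\section{The weighted balance and the upper bound}\label{sec:upper}
Fix $z\in\Omega$ and take $q=q_z$. In the first recursion of
\eqref{eq:recursion}, write
\[
 y_j=\Im\Gamma_j,\qquad X+\ii Y=\ii\eta+\sum_{j=1}^K\Gamma_j,\qquad
 m=Y-\max_{j\leq K}y_j,
\]
so that $\Gamma=g_{V-E}(X+\ii Y)$ and $\Im\Gamma=Y|\Gamma|^2$. Define the typical
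scale, the front position and the weighted mass by
\[
 \tau=\bigl(\EE y_1^{1/4}\bigr)^4,\qquad R=\log(1/\tau),\qquad
 M(s)=\EE\varphi_s(\Gamma).
\]
The quadratic nature of the loss is expressed by two inequalities. First,
\begin{equation}\label{eq:m}
 m\leq\eta+\sum_{i<j}\sqrt{y_iy_j}.
\end{equation}
Second, suppose that $e(0)=\bar e(0)=0$ and $|e'|\leq\bar e'$, with $\bar e$
concave. Then
\begin{equation}\label{eq:defect}
 \Bigl|\sum_{j=1}^Ke(y_j)-e(Y)\Bigr|\leq K\bar e(m).
\end{equation}
Indeed, all but the largest $y_j$ are at most $m$, and
$|e(Y)-e(Y-m)|\leq\bar e(Y)-\bar e(Y-m)\leq\bar e(m)$.

\begin{lemma}\label{lem:identity}
For admissible $s$, put $\kappa_s(r)=\sum_{j=1}^Kk_s(r,y_j)-k_s(r,Y)$. Then
\begin{equation}\label{eq:identity}
 (K\lambda(s)-1)M(s)=\Lambda(s):=
 \EE\int_0^\infty h_s\bigl(X+\ii(Y+r)\bigr)\kappa_s(r)\,\dd r.
\end{equation}
With $a=\Re s$, one has
\begin{equation}\label{eq:kappa}
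 |\kappa_s(r)|\leq Ck_a(r,m)\leq C\min\{r^{-a},m^ar^{-2a}\}.
\end{equation}
\end{lemma}
\begin{proof}
Averaging over $V$ with \eqref{eq:harmonic} gives
\[
 M(s)=\EE\int_0^\infty h_s(X+\ii(Y+r))k_s(r,Y)\,\dd r.
\]
Put $X'+\ii Y'=\ii\eta+\Gamma_2+\cdots+\Gamma_K$. We may realize $W$ as
\begin{equation}\label{eq:W}
 W=V-E-X'-Y'\Ca,
\end{equation}
independently of $\Gamma_1$. By Lemma~\ref{lem:weights} and
\eqref{eq:harmonic},
\[
 \lambda(s)M(s)=\EE\varphi_s(g_W\Gamma_1)
 =\EE\int_0^\infty h_s(\Gamma_1+X'+Y'\Ca+\ii r)k_s(r,y_1)\,\dd r.
\]
Since $h_s$ is bounded and harmonic, averaging over $\Ca$ replaces $Y'\Ca$ by
$\ii Y'$. The argument of $h_s$ becomes $X+\ii(Y+r)$. Summing over the $K$
branches gives \eqref{eq:identity}. All these integrals converge absolutely by
\eqref{eq:h-bounds}, because $\int_0^\infty(y+r)^{a-1}k_a(r,y)\,\dd r$ is a
finite constant independent of $y$. Finally, $k_a(r,\cdot)$ is increasing and
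strictly concave, and $|\partial_yk_s|=(|s|/a)\partial_yk_a$. Thus
\eqref{eq:defect} gives \eqref{eq:kappa}.
\end{proof}

\begin{lemma}\label{lem:moments}
One has $c\eta\leq\tau\leq C$ and $\EE m^{3/4}\leq C\tau^{3/4}$. For each
$a\in(-\frac12,\frac12)$, one has $\EE y_1^a\leq C\tau^a$.
\end{lemma}
\begin{proof}
Averaging over $V$ gives $\PP(|\Gamma|>r)\leq2\|\rho\|_\infty/r$. Using this
bound for the $\Gamma_j$ in \eqref{eq:recursion}, we get
\begin{equation}\label{eq:tails}
 \PP(|\Gamma|>r)+\PP(|\Gamma|<1/r)\leq C/r.
\end{equation}
Since $\eta|\Gamma|^2\leq\Im\Gamma\leq|\Gamma|$, it follows that
$c\eta\leq\tau\leq C$.

Let $0<a<\frac12$. For $\zeta\in\HH$,
\begin{equation}\label{eq:decoupling}
 \EE|V-E-\zeta|^{-2a}\leq C(1+|\zeta|)^{-2a}
 \leq C'\,\EE(1+|V-E-\zeta|^2)^{-a}.
\end{equation}
For the first inequality, note that $\rho(v)\leq C(1+|\zeta|)^{-2}$ where
$|v-E-\zeta|\leq(1+|\zeta|)/4$. For the second, restrict $V$ to a bounded set.
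Take $\zeta=X+\ii Y$ and multiply by $Y^a$. By \eqref{eq:distance} and
Lemma~\ref{lem:weights}, this yields $\EE y_1^a\leq CM(a)$. On the other hand,
\eqref{eq:identity}, \eqref{eq:kappa}, \eqref{eq:h-bounds} and \eqref{eq:m} give
\[
 |K\lambda(a)-1|\,M(a)\leq C\EE m^a
 \leq C\eta^a+C\bigl(\EE y_1^{a/2}\bigr)^2\leq C\tau^a.
\]
Fix $a'\in(a,\frac12)$. By Lemma~\ref{lem:spectral}(i), at least one of
$|K\lambda(a)-1|$ and $|K\lambda(a')-1|$ exceeds a fixed positive constant.
Using that exponent, and Jensen's inequality if necessary, we obtain
$\EE y_1^a\leq C\tau^a$. The case $a=3/8$ and \eqref{eq:m} give the bound on $m$.

For negative moments, put $p(\delta)=\sup_{z\in\Omega}\PP(y_1<\delta\tau)$. The
definition of $\tau$, the bound on $\EE y_1^{1/3}$ and H\"older's inequality
give $p(1/16)<1$. Since $\Im\Gamma\geq|\Gamma|^2\max_jy_j$, \eqref{eq:tails}
gives $p(\delta)\leq p(\delta r^2)^K+C/r$. Letting $\delta\downarrow0$ and then
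$r\to\infty$ shows that $p(0+)\leq p(0+)^K$. Hence $p(0+)=0$.

For $0<a<\frac12$, we have
$(\Im\Gamma)^{-a}\leq(|V-z|^{2a}+\sum_j|\Gamma_j|^{2a})Y^{-a}$. This has finite
mean because $Y\geq\eta$. Separating the event $y_1<\delta\tau$, on which we use
$Y\geq y_2$, gives
\[
 \EE y_1^{-a}\leq C\EE\bigl[(1+|\Gamma_1|^{2a})Y^{-a}\bigr]
 \leq C(\delta\tau)^{-a}
 +C\EE\bigl[1+|\Gamma_1|^{2a};\,y_1<\delta\tau\bigr]\,\EE y_2^{-a}.
\]
By \eqref{eq:tails}, the variables $|\Gamma_1|^{2a}$ are uniformly integrable.
For a fixed small $\delta$, the last term can therefore be absorbed on the left.
\end{proof}

\begin{lemma}\label{lem:loss}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\tau\leq1$, there is a real number
$\mathfrak a\geq c-C(\eta/\tau)^{1/2}$ such that, uniformly for
$|\omega|\leq\omega_0$,
\[
 \Lambda(\hf+\ii\omega)=\tau^{1/2}\bigl[\mathfrak a\,S_\omega(R)+O(1)\bigr].
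\]
\item For each $\tau_0>0$ there is $c(\tau_0)>0$ such that $\tau\geq\tau_0$
implies $\Lambda(\frac12)\geq c(\tau_0)-C\eta^{1/4}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s=\frac12+\ii\omega$. By \eqref{eq:kappa} and \eqref{eq:h-bounds}, the
regions $r\leq\tau$ and $r\geq1$ contribute at most $C\tau^{1/2}$ and
$C\EE m^{1/2}\leq C\tau^{1/2}$ to $\Lambda(s)$.

On $[\tau,1]$, we first replace $h_s(X+\ii(Y+r))$ by $h_s(X)$. The error is at
most
\[
 C\,\EE\int_\tau^1(Y^{1/8}+r^{1/8})\,m^{1/2}\,\frac{\dd r}r
 \leq C\bigl(R\tau^{5/8}+\tau^{1/2}\bigr)\leq C\tau^{1/2}.
\]
Here we used $\EE[m^{1/2}Y^{1/8}]\leq(\EE m^{3/4})^{2/3}(\EE Y^{3/8})^{1/3}$.
Next we replace $\kappa_s(r)$ by $r^{-2s}D_s$, where $D_s=\sum_jy_j^s-Y^s$. The
function $e(y)=r^{2s}k_s(r,y)-y^s$ satisfies
\[
 |e'(y)|=\bigl|sy^{s-1}\bigl((1+2y/r)^{-s-1}-1\bigr)\bigr|
 \leq Cy^{-1/4}r^{-1/4}.
\]
By \eqref{eq:defect}, the second error is at most
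$C\EE m^{3/4}\int_\tau^\infty r^{-5/4}\,\dd r\leq C\tau^{1/2}$. Formula
\eqref{eq:sine} now gives
\[
 \Lambda(s)=\tau^{1/2}\bigl[\mathfrak a(s)S_\omega(R)+O(1)\bigr],\qquad
 \mathfrak a(s)=\tau^{-s}\EE[h_s(X)D_s].
\]
Since $|D_s|\leq Cm^{\Re s}$, the function $\mathfrak a(s)$ is analytic and
uniformly bounded on $\mathcal S$. Cauchy's estimate gives
$\mathfrak a(s)=\mathfrak a(\frac12)+O(\omega)$, so the expansion holds with
$\mathfrak a=\mathfrak a(\frac12)$.

By \eqref{eq:tails} and Lemma~\ref{lem:moments}, the event
\[
 \mathcal E=\{|X|\leq C\text{ and }c\tau\leq y_j\leq C\text{ for all }j\}
\]
has probability at least $\frac12$ for suitable constants. Since $h_{1/2}>0$ and
\[
 D_{1/2}\geq(2-\sqrt2)\min(y_1,y_2)^{1/2}-\eta^{1/2},
\]
the lower bound on $\mathfrak a$ follows.

For (ii), subadditivity gives
\[
 \kappa_{1/2}(r)\geq\Bigl[\sum_jk_{1/2}(r,y_j)
      -k_{1/2}\Bigl(r,\sum_jy_j\Bigr)\Bigr]-k_{1/2}(r,\eta).
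\]
The bracket is nonnegative. By strict concavity and compactness, it has a
positive lower bound depending on $\tau_0$ on $\mathcal E$ for $1\leq r\leq2$.
The last term is at most $\eta^{1/4}r^{-3/4}$, and it contributes at most
$C\eta^{1/4}$ by \eqref{eq:h-bounds}.
\end{proof}

\begin{proposition}\label{prop:upper}
One has $\tau\leq C\Theta(z)$ for $z\in\Omega$.
\end{proposition}
\begin{proof}
Write $\omega=\omega(z)$. Since $\tau\leq C$, we may assume that $\omega$ and
$\eta$ are smaller than constants to be chosen, with $\omega<\omega_0$. We may
also assume that $\tau/\eta$ is so large that the lower bound on $\mathfrak a$
in Lemma~\ref{lem:loss} is at least $c/2$.

By Lemma~\ref{lem:spectral}(iii), $K\lambda(\frac12)-1\leq C\omega^2$. As
$0<M(\frac12)\leq C$, identity \eqref{eq:identity} gives
$\Lambda(\frac12)\leq C\omega^2$. Lemma~\ref{lem:loss}(ii) then shows that $R$
exceeds any prescribed constant, provided that $\omega$ and $\eta$ are small
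enough.

If $\omega>0$, then $K\lambda(\frac12+\ii\omega)=1$, so
$\Lambda(\frac12+\ii\omega)=0$. If $\omega=0$, then $\Lambda(\frac12)\leq0$. In
both cases Lemma~\ref{lem:loss}(i) gives $S_\omega(R)\leq C_1$, with $C_1$
independent of the smallness conditions. Choose those conditions so that
$R>\pi C_1/2$. This excludes $\omega=0$. Since
\[
 S_\omega(R)\geq\frac2\pi\min\{R,\pi/\omega-R\}
 \quad\text{for }0\leq R\leq\pi/\omega,
\]
we conclude that $R\geq\pi/\omega-\pi C_1/2$.
\end{proof}

\section{The lower bound}\label{sec:lower}
At most one branch can carry more than half of $Y$. This gives a linear
inequality for the law of $\Gamma$, which we test against a subsolution built
from the first arch of \eqref{eq:weight-expansion}.

\begin{proposition}\label{prop:lower}
There is $\omega_1\in(0,\omega_0]$ with the following property. If $z\in\Omega$,
$0<\omega\leq\omega_1$ and $K\lambda_z(\frac12+\ii\omega)\geq1$, then
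$R\leq\pi/\omega+C$.
\end{proposition}
\begin{proof}
Put $\ell=\pi/\omega$, $\lambda_*=\lambda(\frac12+\ii\omega)$ and $\delta=1/36$.
For $\varepsilon\in(0,1)$ and $B>0$ to be fixed, define
\[
 \psi=\Re\varphi_{1/2+\ii\omega}+\ee^{-\delta(\ell+B)}\varphi_{1/2-\delta}
       -\varepsilon\ee^{-2\delta(\ell+B)}\varphi_{1/2-2\delta},\qquad
 u=\ee^{\delta(d-\ell-B)}.
\]
By Lemma~\ref{lem:spectral}, $\lambda_*$ is real and
$\lambda(\frac12-\delta)-\lambda_*\geq c$. Lemma~\ref{lem:weights} therefore
gives $P\psi-\lambda_*\psi\geq\ee^{-d/2}(cu-C\varepsilon u^2)$. Fix
$\varepsilon$, independently of $B$ and $\omega$, so that
\begin{equation}\label{eq:gain}
 P\psi-\lambda_*\psi\geq c\,\ee^{-d/2}u\quad\text{for }d\leq\ell+B.
\end{equation}
The same lemma gives
$\ee^{d/2}\psi\leq\beta S_\omega(d)+C_2-c_2u^2$, with $C_2,c_2>0$ independent of
$B$. Fix $B$ with $(2B/\pi)\inf\beta>C_2$. On $[\ell+B,3\ell/2]$ one has
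$S_\omega\leq-2B/\pi$. For $d\geq3\ell/2$, one has $S_\omega\leq\ell$ and
$u^2\geq\ee^{\delta(\ell-2B)}$. If $\omega_1$ is small, it follows that
\begin{equation}\label{eq:support}
 \{\psi>0\}\subset\{d\leq\ell+B\}.
\end{equation}

We next check that $\PP(\psi(\Gamma)>0)>0$. By \eqref{eq:I}, there is
$v\in\supp\rho$ with $|v-E|\leq2\sqrt K-c$. The support of the law of $\Gamma$
is invariant under $\zeta\mapsto1/(v-z-K\zeta)$. It therefore contains the
attracting fixed point $\zeta_*\in\HH$ of this map, which is the Green function
of the rooted tree with constant potential $v$. Since
$K\zeta_*^2-(v-z)\zeta_*+1=0$ and $|v-E|\leq2\sqrt K-c$, this point stays in a
compact subset of $\HH$. On that set, \eqref{eq:polar} shows that
$\varphi_{1/2}\geq c$ and that $\psi-\varphi_{1/2}\to0$ uniformly as
$\omega\to0$. Hence $\psi(\zeta_*)>0$ if $\omega_1$ is small.

Use the realization \eqref{eq:W}. For $\zeta=x+\ii y$, put
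\[
 \zeta'=\zeta+Y'(\ii-\Ca),\qquad N=|\zeta'-\zeta|/y,\qquad
 \widetilde P\phi(\zeta)=\EE\bigl[\phi(g_W\zeta');\,N<1\bigr].
\]
For $\zeta=\Gamma_1$, one has $g_W\zeta'=\Gamma$, and $N<1$ implies $y_1>Y/2$.
The events $\{y_j>Y/2\}$ are disjoint. Thus the bounded function
$\psi_+=\max(\psi,0)$ satisfies
\begin{equation}\label{eq:exclusive}
 \EE\psi_+(\Gamma)\geq K\,\EE\bigl[\psi_+(\Gamma);\,y_1>Y/2\bigr]
 \geq K\,\EE\widetilde P\psi_+(\Gamma_1).
\end{equation}

It remains to compare $\widetilde P\psi$ with $P\psi$. Put
$\Psi=\ee^{-d/2+2\delta|d-\ell|}$. Since $|S_\omega(d)|\leq|d-\ell|$, each of
the three terms of $\psi$ is bounded by $C\Psi$. Each $\varphi_s$ solves
$y^2\Delta\varphi_s=s(s-1)\varphi_s$, an equation invariant under hyperbolic
isometries. Interior elliptic estimates therefore bound the hyperbolic gradient
of $\psi$ by $C\Psi$ as well. The distance between $g_W\zeta$ and $g_W\zeta'$
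equals that between $\zeta$ and $\zeta'$, which is at most $N$. Hence
\[
 |P\psi-\widetilde P\psi|(\zeta)\leq C\,\EE[\min(1,N)\Psi(g_W\zeta)]
 \leq C\bigl(\EE N^{1/4}\bigr)^{1/3}\bigl(\EE\Psi(g_W\zeta)^{3/2}\bigr)^{2/3}.
\]
By Lemma~\ref{lem:moments} and \eqref{eq:distance},
$\EE N^{1/4}\leq C(\t au/y)^{1/4}\leq C\ee^{(d-R)/4}$. Also by
\eqref{eq:distance},
\[
 \EE\,\ee^{d(\zeta)-d(g_W\zeta)}\leq2\,\EE\frac{1+|\zeta|^2}{1+|W-\zeta|^2}
 \leq2+2\,\EE\sigma(W,x)\leq C.
\]
The function $\Psi^{3/2}$ is the maximum of two multiples of $\ee^{-bd}$, with
$b=\frac34\pm3\delta\in(0,1)$. Jensen's inequality therefore gives
$\EE\Psi(g_W\zeta)^{3/2}\leq C\Psi(\zeta)^{3/2}$. As $1/12=3\delta$ and $B$ is
fixed, we obtain
\begin{equation}\label{eq:error}
 |P\psi-\widetilde P\psi|\leq C\ee^{3\delta(d-R)}\Psi
 \leq C\ee^{3\delta(\ell-R)}\ee^{-d/2}u\quad\text{for }d\leq\ell+B.
\end{equation}

Suppose that $R-\ell$ exceeds a sufficiently large constant. Then
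\eqref{eq:gain}, \eqref{eq:support} and \eqref{eq:error} give
$\widetilde P\psi_+\geq\widetilde P\psi>\lambda_*\psi$ on $\{\psi>0\}$.
Elsewhere $\widetilde P\psi_+\geq0=\lambda_*\psi_+$. Now \eqref{eq:exclusive}
yields $\EE\psi_+(\Gamma)>K\lambda_*\EE\psi_+(\Gamma)$, which contradicts
$K\lambda_*\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
When $\omega(z)>0$, apply Proposition~\ref{prop:lower} with
$\omega=\min\{\omega(z),\omega_1\}$. Together with $\tau\geq c\eta$ and
Proposition~\ref{prop:upper}, this gives $\tau\asymp\Theta(z)$.

Put $\widehat X+\ii\widehat Y=\ii\eta+\sum_{j=1}^{K+1}\Gamma_j$, so that
$\Im G=\widehat Y|G|^2$. For $0<a<\frac12$, \eqref{eq:decoupling} and
Lemma~\ref{lem:moments} give
\[
 \EE(\Im G)^a\leq C\EE\widehat Y^a\leq C\tau^a,\qquad
 \EE(\Im G)^{-a}\leq C\EE\bigl[(1+|\Gamma_1|^{2a})y_2^{-a}\bigr]\leq C\tau^{-a}.
\]
The product of these two moments is at least one, which gives the matching lower
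bounds. This proves (i).

Averaging over $V$ gives
\begin{equation}\label{eq:second}
 \EE|G|^2=\pi\,\EE\bigl[\widehat Y^{-1}\rho(E+\widehat X+\widehat Y\Ca)\bigr].
\end{equation}
Since $K+1\geq3$, one has $\widehat Y^{-1}\leq(y_1y_2y_3)^{-1/3}$. Thus
$\EE|G|^2\leq C/\tau$. The factor $\rho(E+\widehat X+\widehat Y\Ca)$ is bounded,
and its mean is $\EE q_z(\xi_1+\xi_2)\geq c$ by Lemma~\ref{lem:compact}. For a
large constant $C_3$, at least half of this mean comes from
$\{\widehat Y\leq C_3\tau\}$, by Lemma~\ref{lem:moments}. Hence
$\EE|G|^2\geq c/\tau$.
\end{proof}

\section{Boundary values and mobility edges}\label{sec:edge}
On $C(\Rh)$, the operator $P$ equals $T_0$. Its adjoint on $L^1$ is
$P^*\nu=\iota(q*\check\nu)$, and the linearization of \eqref{eq:real} is $KP^*$.
We show that, on functions of integral zero, the powers of this linearization
still decay slightly beyond the mobility edge.

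\begin{lemma}\label{lem:contraction}
There is $\theta<1$ such that, for $q\in\mathcal Q$, $n\geq0$ and real
$\nu\in L^1$ with $\int\nu=0$,
\[
 \|(P^*)^n\nu\|_1\leq C\bigl(\theta\lambda(\hf)\bigr)^n\|\nu\|_1.
\]
\end{lemma}
\begin{proof}
Let $\phi\in C(\Rh)$ be real, with $|\phi|\leq1$. By \eqref{eq:T},
$|(P\phi)'|\leq C$ on $\R$. With a cutoff, write
$(P\phi)(1/u)=\phi_1(u)+\phi_2(u)$, where $\phi_1$ is bounded and supported in
$[-2,2]$, and $\|\phi_2'\|_\XX\leq C$. Then
\[
 (P^2\phi)'(x)=\int q'(x+u)\phi_1(u)\,\dd u-\int q(x+u)\phi_2'(u)\,\dd u
\]
is bounded in $\XX$ by Lemma~\ref{lem:compact}. Thus $P^2\phi$ is uniformly
Lipschitz for $\ch$.

Let $g^{(n)}=g_{W_n}\circ\cdots\circ g_{W_1}$, with independent $W_j$ of density
$q$. Put $\sigma_n(x)=\prod_{j\leq n}\sigma(W_j,g^{(j-1)}x)$, so that
$\EE\sigma_n(x)^s=T_s^n1(x)$. By \eqref{eq:chordal} and $\ch\leq1$,
\[
 \ch(g^{(n)}x,g^{(n)}x')\leq\min(1,\sigma_n(x))+\min(1,\sigma_n(x')).
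\]
Now $\min(1,\sigma)=\sigma^{1/2}\ee^{-|\log\sigma|/2}$. The convolution of
$\ee^{-|r|/2}$ with a Fej\'er kernel of bandwidth $\omega_0$ is at least
$c\ee^{-|r|/2}$. Its Fourier transform is bounded and supported in
$[-\omega_0,\omega_0]$. Therefore Lemma~\ref{lem:spectral} gives
\[
 \EE\min(1,\sigma_n(x))\leq C\int_{-\omega_0}^{\omega_0}\|T_{1/2+\ii\omega}^n\|\,\dd\omega
 \leq C\lambda(\hf)^n\int_\R\ee^{-cn\omega^2}\,\dd\omega
 \leq\frac{C\lambda(\hf)^n}{\sqrt n}.
\]
Since $P$ preserves constants and $\lambda(\frac12)\asymp1$, we obtain
$\osc P^{n+2}\phi\leq Cn^{-1/2}\lambda(\frac12)^{n+2}\osc\phi$. Fix $n$ with
$Cn^{-1/2}\leq\frac12$ and iterate. The lemma follows by duality.
\end{proof}

We shall use one elementary observation. For
$\omega,\tilde\omega\in[0,\omega_0]$ and $0<\eta\leq1$,
\begin{equation}\label{eq:stability}
 |\omega^2-\tilde\omega^2|\leq C\eta^{1/8}\quad\Longrightarrow\quad
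 \eta+\ee^{-\pi/\omega}\asymp\eta+\ee^{-\pi/\tilde\omega}.
\end{equation}
Only small $\eta$ matters. If both numbers are at most $\pi/\log(1/\eta)$, both
sides are comparable to $\eta$. Otherwise
$|1/\omega-1/\tilde\omega|\leq C\eta^{1/8}\log^3(1/\eta)$.

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Fix $\varepsilon_0>0$ with $\theta(1+\varepsilon_0)<1$, and put
$\Omega'=\{z\in\Omega:K\lambda_z(\frac12)<1+\varepsilon_0\}$. For each $t$, the
function $\mu_z(t)=\pi^{-1}\EE\Im(t-\Gamma(z))^{-1}$ is positive and harmonic in
$z\in\HH$. Its derivatives of order $j$ are thus at most
$C_j\eta^{-j}\mu_z(t)$, and $z\mapsto\mu_z$ is smooth with values in $\XX$.

Let $\rho_z$ be the density of $V-E-\eta\Ca$. Then
$q_z=\rho_z*\check\mu_z^{*(K-1)}$ and $\mu_z=\iota(\rho_z*\check\mu_z^{*K})$.
For $\partial\in\{\partial_E,\partial_\eta\}$,
\begin{equation}\label{eq:derivative}
 \partial\mu_z=\iota(\partial\rho_z*\check\mu_z^{*K})+KP^*\partial\mu_z,
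\end{equation}
and each term has integral zero. On $\Omega'$, Lemma~\ref{lem:contraction}
allows us to solve \eqref{eq:derivative} by a uniformly convergent Neumann
series. Hence
$\|\partial\mu_z\|_1+\|\partial q_z\|_1\leq C\|\partial\rho_z\|_1$.

Bounded variation gives $\|\partial_E\rho_z\|_1\leq C$ and
$\|\rho(\cdot+t)-\rho\|_1\leq C|t|^{1/2}$. The density $c_\eta$ of $\eta\Ca$
satisfies $\int\partial_\eta c_\eta=0$ and
$|\partial_\eta c_\eta|\leq c_\eta/\eta$. Therefore
$\|\partial_\eta\rho_z\|_1\leq C\eta^{-1/2}$. Integrating along a segment
$[z,z']\subset\Omega'$ and using Lemma~\ref{lem:spectral}(ii), we get
\begin{equation}\label{eq:holder}
 \|\mu_z-\mu_{z'}\|_1+\|q_z-q_{z'}\|_1\leq C|z-z'|^{1/2},\qquad
 \sup_{\mathcal S}|\lambda_z-\lambda_{z'}|\leq C|z-z'|^{1/8}.
\end{equation}

By continuity and \eqref{eq:holder}, there is $r_0>0$ such that no segment in
$\Omega$ of length at most $r_0$ can leave $\Omega'$ if it starts where
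$K\lambda_z(\frac12)\leq1+\varepsilon_0/2$. Thus $\Omega'$ contains all points
of $\Omega$ at distance less than $r_0$ from $\LL$. Put
$U=\{E\in I:\operatorname{dist}(E,\LL)<r_0/2\}$. By \eqref{eq:holder}, $\mu_z$,
$q_z$ and $\lambda_z$ extend continuously to $U$. In particular, $\LL$ is
closed. Lemma~\ref{lem:spectral}(iii) and \eqref{eq:holder} give
$|\omega(E+\ii\eta)^2-\omega(E)^2|\leq C\eta^{1/8}$ for $E\in U$. Hence
\eqref{eq:stability} proves \eqref{eq:real-theta}. For $E\notin\LL$, the same
lemma gives $\liminf_{\eta\downarrow0}\omega(E+\ii\eta)>0$.

We turn to differentiability. For $\partial=\partial_E$, the source in
\eqref{eq:derivative} is $b_z=\iota(q_z'*\check\mu_z)$, where
$q_z'=\dd\rho*n_z$ as in Lemma~\ref{lem:compact}. Both $q_z'$ and $b_z$ are
bounded in $\XX$. They are continuous in $L^1$ up to $U$, because $\mu_z$ and
hence $n_z$ are. The Neumann series shows that $\partial_E\mu_z$ has the same
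continuity. Next, $|P^*\nu(t)|\leq C\|\nu\|_1t^{-2}$, so \eqref{eq:splitting}
shows that $(P^*)^2$ is uniformly bounded from $L^1$ to $\XX$. Consequently,
\[
 \partial_E\mu_z=b_z+KP^*b_z+K^2(P^*)^2\partial_E\mu_z
\]
is bounded in $\XX$. By the product rule, $\partial_Eq_z$ is also bounded in
$\XX$ and continuous in $L^1$ up to $U$. By \eqref{eq:T-bound}, the operator
$\partial_ET_s[q_z]=T_s[\partial_Eq_z]$ is then norm continuous up to $U$. Thus
$T_s[q_E]$ is $C^1$ in $E$, and so is its simple eigenvalue. This proves (i).

For (ii), the resolvent identity gives $\sum_x|G(o,x;z)|^2=\Im G(z)/\eta$, which
increases as $\eta$ decreases. On $\LL$ one has $\omega(E)=0$. The claim follows
from Theorem~\ref{thm:main}, \eqref{eq:real-theta} and monotone convergence.

For (iii), continuity gives $K\lambda_{E_c}(\frac12)=1$. For $E\notin\LL$ near
$E_c$, the equation $K\lambda_E(\frac12+\ii\omega(E))=1$ reads
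\[
 \lambda_E(\hf)-\lambda_{E_c}(\hf)
 =\hf\,\partial_s^2\lambda_E(\hf)\,\omega(E)^2+O(\omega(E)^4).
\]
The left side is positive and equals
$(|\partial_E\lambda_{E_c}(\frac12)|+o(1))|E-E_c|$. This gives
\eqref{eq:exponent}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ipr}]
Let $f\in C_c(\R)$. The kernel
\[
 \frac\eta\pi\int_\R\frac{f(E)\,\dd E}{(t-E-\ii\eta)(t'-E+\ii\eta)}
\]
is bounded by $\|f\|_\infty$ and tends to $f(t)\1_{\{t=t'\}}$ as
$\eta\downarrow0$. Integrate it against $\nu_o(\dd t)\nu_o(\dd t')$ and take
expectations. It follows that $(\eta/\pi)\EE|G(E+\ii\eta)|^2\,\dd E$ converges
vaguely to the measure in the statement. By \eqref{eq:second}, these densities
are bounded by $\|\rho\|_\infty$, so the convergence holds on every bounded
Borel set. On $I$ they are comparable to $\eta/\Theta(E+\ii\eta)$. By
Theorem~\ref{thm:edge}(i), this ratio is comparable to one on $\LL$ and tends to
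zero on $I\setminus\LL$. Dominated convergence finishes the proof.
\end{proof}

\section{Cauchy disorder and further discussion}\label{sec:cauchy}

\begin{proof}[Proof of Theorem~\ref{thm:cauchy}]
We first compute $q_{\ii\eta}$ by Lloyd's argument \cite{Lloyd}. On a finite
tree, $\Gamma(z)$ is a holomorphic $\HH$-valued function of each $V_x$ in the
lower half-plane. The mean of a bounded harmonic function of $\Gamma(z)$ is
therefore obtained by setting every $V_x$ equal to $-\ii\gamma$. Let the depth
tend to infinity. Then $\mu_{\ii\eta}$ and $q_{\ii\eta}$ are centred Cauchy
densities with scales $\mathsf g(\gamma+\eta)$ and $b(\gamma+\eta)$, where
\[
 \mathsf g(\gamma)=\frac{\sqrt{\gamma^2+4K}-\gamma}{2K},\qquad
 b(\gamma)=\gamma+(K-1)\mathsf g(\gamma),\qquad b'(\gamma)>\hf.
\]
Let $c_b$ be the centred Cauchy density of scale $b$, and let
$\lambda(\gamma,s)$ be the principal eigenvalue of $T_s[c_{b(\gamma)}]$. Then
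$\lambda_{\ii\eta}(s)=\lambda(\gamma+\eta,s)$. Since $b\mapsto c_b$ is real
analytic with values in $\XX$, the eigenvalue is analytic in $(\gamma,s)$.

Take $s=\frac12$ and write $\lambda=\lambda(\gamma,\frac12)$. The eigenfunction
$f=f_{1/2}$ is positive and belongs to $L^2(\R)$. It is even, by simplicity. Let
$Jf(u)=|u|^{-1}f(1/u)$, which defines a unitary involution of $L^2$, and let
$\mathcal C_b$ be convolution with $c_b$. Then $\lambda f=\mathcal C_bJf$, and
$Jf$ is a left eigenvector, as in \eqref{eq:duality}. Differentiating in $b$ and
using Plancherel's theorem gives
\[
 \partial_b\lambda\,\langle Jf,f\rangle=\langle Jf,\partial_b\mathcal C_bJf\rangle
 =-\frac1{2\pi}\int_\R|p|\,\ee^{-b|p|}\,|\widehat{Jf}(p)|^2\,\dd p<0.
\]
Thus $\partial_\gamma\lambda(\gamma,\frac12)<0$ for every $\gamma>0$.

Let $\xi$ have density $c_{\mathsf g(\gamma)}$. By \eqref{eq:real}, $g_W\xi$ has
the same law as $\xi$. Apply Jensen's inequality to
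$\lambda f(x)=\EE[|g_Wx|f(g_Wx)]$ and average over $x=\xi$. This gives
$\log\lambda\geq\EE\log|\xi|=\log\mathsf g(\gamma)$. Hence $K\lambda>1$ for
$\gamma<K-1$. For large $\gamma$, let $\chi_0$ be multiplication by
$\1_{[-1,1]}$. Since $J=\chi_0J+J\chi_0$,
\[
 \lambda^2\leq\|\mathcal C_bJ\mathcal C_b\|_{L^2\to L^2}
 \leq2\|\chi_0\mathcal C_b\|_{L^2\to L^2}
 \leq2\sqrt2\,\|c_b\|_2\to0\quad\text{as }b\to\infty.
\]
There is therefore a unique $\gamma_c$ with $K\lambda(\gamma_c,\frac12)=1$, and
$\gamma_c\geq K-1$. Set
\begin{equation}\label{eq:AK}
 A_K=\pi\left(\frac{\partial_s^2\lambda(\gamma_c,\hf)}
                   {2|\partial_\gamma\lambda(\gamma_c,\hf)|}\right)^{1/2}
 \in(0,\infty).
\end{equation}

Define $\omega_\gamma$ by \eqref{eq:omega} with $\lambda(\gamma,\cdot)$. It
vanishes exactly for $\gamma\geq\gamma_c$, and $\omega_\gamma^2$ is locally
Lipschitz by Lemma~\ref{lem:spectral}(iii). By \eqref{eq:stability},
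$\Theta(\ii\eta)\asymp\eta+\ee^{-\pi/\omega_\gamma}$. The implicit function
theorem in the variable $\omega^2$ gives, as $\gamma\uparrow\gamma_c$,
\[
 \omega_\gamma^2=\frac{\pi^2}{A_K^2}(\gamma_c-\gamma)+O((\gamma_c-\gamma)^2),
 \qquad
 \frac\pi{\omega_\gamma}=\frac{A_K}{\sqrt{\gamma_c-\gamma}}+o(1).
\]
Theorem~\ref{thm:main}, which is locally uniform in $\gamma$, completes the
proof.
\end{proof}

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:edge} and Corollary~\ref{cor:ipr} need no
transversality. It enters only through the finiteness of $A$ in
\eqref{eq:exponent}. We do not prove that
$\partial_E\lambda_{E_c}(\frac12)\neq0$ for a general density. At an edge where
this derivative vanishes, the order parameter is still comparable to
$\ee^{-\pi/\omega(E)}$, and it decays faster than $\exp(-A'|E-E_c|^{-1/2})$ for
every $A'$. We also do not identify the limit law of
$\ee^{\pi/\omega(E)}\Im G(E+\ii0)$. Theorem~\ref{thm:main} shows that these
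variables, defined for almost every $E\in U\setminus\LL$, are tight in
$(0,\infty)$.
\end{remark}

\end{document}
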